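\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}

\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\gw}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\til}[1]{\widetilde{#1}}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathbb B}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Pluriclosed flow on Enoki surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that pluriclosed flow exists for all time, from arbitrary initial data, on Enoki surfaces. These are the generic class VII surfaces with $b_2>0$ containing a global spherical shell. We also obtain the Streets--Tian maximal existence conjecture on their blowups, and rule out finite time Type I singularities on all Kato surfaces.
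\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cone conjecture for pluriclosed flow on class VII surfaces}

The pluriclosed flow of Streets and Tian \cite{PCF} extends K\"ahler--Ricci flow to Hermitian metrics with $\del\delb\gw=0$. Every compact complex surface carries such metrics. A principal motivation for the flow has been the study of class $\mathrm{VII}_0^+$, the minimal surfaces with $b_1=1$, Kodaira dimension $-\infty$ and $b_2>0$ \cite{PCFReg,Geom}. Let $\mathcal P$ be the cone of Aeppli classes of pluriclosed metrics. It is conjectured in \cite[Conjecture 5.2]{PCFReg} that the flow starting at $\gw_0$ is smooth until
\begin{align*}
\tau^*=\sup\{t>0\ |\ [\gw_0]-tc_1(M)\in\mathcal P\}.
\end{align*}
In class $\mathrm{VII}_0^+$ one has $\tau^*=\infty$, so the prediction is global existence.

Streets recently proved the conjecture on K\"ahler manifolds \cite{Kahler}. Among non-K\"ahler manifolds it is known for Bismut-flat backgrounds and minimal surfaces of nonnegative Kodaira dimension \cite{GJS}, for Oeljeklaus--Toma manifolds \cite{SW}, and for various quotients of Lie groups and torus bundles \cite{FSV}. To our knowledge it has not been established on any surface of class $\mathrm{VII}_0^+$.

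The standard examples in this class are the \emph{Kato surfaces}, those containing a global spherical shell \cite{Kato,Dloussky}. They are built from a sequence of $b_2$ blowups of a ball. When the blown up points are in general position one obtains the \emph{Enoki surfaces}. Equivalently, these are the surfaces of class $\mathrm{VII}_0^+$ with a nonzero divisor of square zero \cite{Enoki}. They exist for each $b_2\geq1$ and include the parabolic Inoue surfaces. We settle the conjecture for all of them.

\begin{thm}\label{t:main}
Let $M$ be a compact complex surface whose minimal model is an Enoki surface, and let $\gw_0$ be any pluriclosed metric on $M$. Then the pluriclosed flow starting at $\gw_0$ is smooth on $[0,\tau^*)$. In particular, on an Enoki surface it is smooth on $[0,\infty)$.
\end{thm}

\noindent The proof builds on the central idea of \cite{Kahler}. There the metric is written in terms of a moving background, a $(1,0)$-form $\beta$ and a function $f$. A Lelong--Jensen estimate turns a bound for $|\beta|_g$ into a Gaussian bound for $f$, and $|\beta|_g$ obeys a maximum principle because the background is K\"ahler. In our setting the torsion of the background cannot be removed, and it forces the equation for $\beta$.

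On a surface, the square of this forcing term is at most a multiple of the inverse trace of the metric, provided the volume form is bounded below. Over the last $\ep$ of time before a putative singularity this gives $\sup|\beta|_g^2\leq C_\ep+C\ep\sup f$. A pointwise form of the Lelong--Jensen estimate gives $\sup f\leq C(1+\sup|\beta|^2_g)$, and for small $\ep$ the two inequalities bound $f$. The resulting extension criterion (Theorem \ref{t:criterion}) holds on every compact complex surface. It asks for a lower bound on the logarithm $W$ of the dilaton-weighted volume form.

The usual source of such a bound is a semipositive metric on the canonical bundle, and this does not exist in class $\mathrm{VII}_0^+$. We work instead on the infinite cyclic cover. For an Enoki surface, the canonical bundle over $N$ consecutive fundamental domains has a semipositive metric with weight of size $O(N^2)$ (Proposition \ref{p:Enoki}). We localize the maximum principle to such a region using a solution $u$ of the heat equation on the cover. The size of the region is dictated by how far $u$ has moved from its initial value. By adding multiples of $u$ to the dilaton in the scalar curvature monotonicity of \cite{Scalar}, we show that $u$ moves by $O(\sqrt{\ep\sup|W|})$ in time $\ep$. This square root exactly compensates the quadratic growth of the weights, and the volume bound follows.

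\subsection{Singularities on general Kato surfaces}

For the remaining Kato surfaces, the Inoue--Hirzebruch and intermediate ones, we do not prove the conjecture. The weights still exist, but we have no quadratic bound for them. Their existence is enough to show that a premature singularity would have to form much faster than the Type I rate $(\tau-t)^{-1}$.

\begin{thm}\label{t:Kato}
Let $M$ be a compact complex surface whose minimal model is a Kato surface, and let $g_t$ be a pluriclosed flow on $[0,\tau)$ with $\tau<\tau^*$. Suppose that its Chern scalar curvature and torsion satisfy
\begin{align*}
\sup_M\left(|s_C|+|T|^2_g\right)\leq C(\tau-t)^{-a}
\end{align*}
for some $a<2$. Then the flow extends smoothly past $\tau$.
\end{thm}

\section{An extension criterion on complex surfaces}\label{s:criterion}

\subsection{Conventions and the weighted volume form}

In this section $M$ is any compact complex surface, $g=g_t$ is a pluriclosed flow on $[0,\tau)$ with $\tau<\infty$, and $h=g_0$. Positive constants $c,C$ may depend on $g_0$, $\tau$ and fixed auxiliary data, but not on $t$. We identify a Hermitian tensor with its $(1,1)$-form. Norms are taken with respect to $g$ unless indicated. For a $(1,0)$-form $\beta$ write
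\begin{align*}
|\beta|^2=g^{i\bar j}\beta_i\overline{\beta_j},\qquad
\dv\beta=g^{i\bar j}\del_{\bar j}\beta_i,\qquad
(\DD\beta)_{i\bar j}=\del_{\bar j}\beta_i+\del_i\overline{\beta_j}.
\end{align*}
The tensors $\DD\beta$ are exactly the Aeppli-trivial ones. Set
\begin{align*}
T_{ij\bar k}=\del_ig_{j\bar k}-\del_jg_{i\bar k},\qquad \theta_i=g^{j\bar k}T_{ij\bar k},\qquad
\Delta=g^{i\bar j}\del_i\del_{\bar j},\qquad \square=\del_t-\Delta,
\end{align*}
so that $|T|^2=2|\theta|^2$. Let $v=\log(\gw^2/\gw_h^2)$, and let $\rho=-\ddb\log\det h$, whose class we denote by $c_1(M)$. The flow equation is
\begin{align}\label{f:flow}
\del_tg=-\rho+\DD\left(\tfrac12\del v-\theta\right)=-S+Q,
\end{align}
where $S$ is the second Chern--Ricci curvature and $Q_{i\bar j}=g^{k\bar l}g^{m\bar n}T_{ik\bar n}\overline{T_{jl\bar m}}$ \cite{PCF}. We use the standard identities
\begin{align}\label{f:basic}
\int_M\dv\beta\,dV_g=-\int_M\langle\beta,\theta\rangle\,dV_g,\qquad
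\int_M\Delta\psi\,dV_g=0,\qquad
\square\log\det g=2|\theta|^2.
\end{align}
The last of these also reads $\del_tv=-s_C+2|\theta|^2$.

Two results about the flow will be quoted.

\smallskip
\noindent\textbf{(A) Scalar curvature monotonicity} \cite{Scalar}. If $\square\psi=|\theta|^2$, then
\begin{align*}
\mathcal R^\psi:=s_C+2\Delta\psi-|\theta-\del\psi|^2\qquad\text{satisfies}\qquad\square\mathcal R^\psi\geq0.
\end{align*}
Here $2\mathcal R^\psi$ is the weighted scalar curvature $R^{H,\psi}$ of generalized Ricci flow, expressed in Hermitian terms as in \cite[\S2]{Kahler}. The inequality comes from a pointwise identity, so $\psi$ need only be defined locally.

\smallskip
\noindent\textbf{(B) The generalized metric} \cite{BI,JS,GJS}. There are a holomorphic structure on $T^{1,0}\oplus\Lambda^{1,0}$ and $(2,0)$-forms $\sigma_t$, with $\sigma_0=0$, such that the Hermitian metrics
\begin{align*}
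|X+\eta|^2_{G_t}=|X|^2+|\eta+i_X\sigma_t|^2
\end{align*}
solve $G^{-1}\del_tG=-\sqrt{-1}\Lambda_\gw F_G$. If $G_t$ is uniformly equivalent to $G_0$ on $[0,\tau)$, then the flow extends smoothly past $\tau$.

\smallskip
Following \cite{Scalar,Kahler}, we introduce the dilaton $\phi$ and the weighted volume form by
\begin{align*}
\square\phi=|\theta|^2,\quad\phi_0=0,\qquad W=v-2\phi,\qquad d\mu=e^{-2\phi}dV_g=e^WdV_h.
\end{align*}

\begin{lemma}\label{l:W}
Let $\zeta=\theta-\del\phi$. Then $W\leq v$ and $\del_tW\leq C-|\zeta|^2$, and in particular $W\leq C$. If $\vartheta$ is a local nowhere vanishing holomorphic $2$-form, then
\begin{align*}
\square\left(W-\log|\vartheta|_h^2\right)=0.
\end{align*}
\end{lemma}

\begin{proof}
The maximum principle gives $\phi\geq0$, and with (A) it gives $\mathcal R^\phi\geq-C$. Moreover
\begin{align}\label{f:Wdot}
\del_tW=-s_C-2\Delta\phi=-\mathcal R^\phi-|\zeta|^2.
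\end{align}
In coordinates, $W-\log|\vartheta|_h^2$ differs from $\log\det g-2\phi$ by a time-independent pluriharmonic function. So the last claim follows from (\ref{f:basic}).
\end{proof}

The rest of this section proves the following criterion.

\begin{thm}\label{t:criterion}
Suppose $[\gw_0]$ and $[\gw_0]-\tau c_1(M)$ contain pluriclosed metrics $\hat\gw_0$ and $\hat\gw_\tau$. Suppose there is an integrable function $\mathcal J:M\to[-\infty,\infty)$ such that
\begin{align}\label{f:hyp}
W\geq\mathcal J\quad\text{on }M\times[0,\tau),\qquad
|\del\hat\gw_0|_h^2+|\del\hat\gw_\tau|_h^2\leq Ce^{\mathcal J}.
\end{align}
Then the flow extends smoothly past $\tau$. In particular, it extends if $\tau<\tau^*$ and $W$ is bounded below.
\end{thm}

\subsection{Moving background and \texorpdfstring{$(\beta,f)$}{(beta,f)}-reduction}

We assume the hypotheses of Theorem \ref{t:criterion} until the end of the section. We first derive the reduction of \cite{BI}, keeping track of the background torsion.

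Let $\hat g_t$, $0\leq t\leq\tau$, interpolate linearly between $\hat g_0$ and $\hat g_\tau$. There are smooth $(1,0)$-forms $\alpha_0,\alpha'$ with $g_0=\hat g_0+\DD\alpha_0$ and $\del_t\hat g=-\rho+\DD\alpha'$. Put
\begin{align*}
\alpha=\alpha_0+\int_0^t\left(\tfrac12\del v-\theta-\alpha'\right)dt,
\end{align*}
so that $g=\hat g+\DD\alpha$ by (\ref{f:flow}). Let $\Phi$ be the complex-valued solution of
\begin{align*}
\square\Phi=\tfrac12v-\dv\alpha,\qquad\Phi_0=0,
\end{align*}
and set $\beta=\alpha-\del\Phi$ and $f=2\re\Phi$. Then
\begin{gather}\label{f:reduction}
\begin{gathered}
g=\hat g+\DD\beta+\ddb f,\qquad \del_t\beta=\del\dv\beta-\theta-\alpha',\\
\del_tf=v-2\re\dv\beta,\qquad\square f=\tr_g\hat g+v-2.
\end{gathered}
\end{gather}
The first equation gives $T_{ij\bar k}=\hat T_{ij\bar k}+\del_{\bar k}(\del_i\beta_j-\del_j\beta_i)$. Trace this with $g$ and substitute in the second equation. Writing $\nabla$ for the Chern connection and $\hat\theta_i=g^{j\bar k}\hat T_{ij\bar k}$, we obtain
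\begin{align}\label{f:beta}
\del_t\beta_i=g^{j\bar k}\nabla_j\nabla_{\bar k}\beta_i-g^{j\bar k}T_{ij}^p\nabla_{\bar k}\beta_p-\hat\theta_i-\alpha'_i.
\end{align}

\subsection{Maximum principle estimates}

\begin{prop}\label{p:f}
For a suitable constant $C_1$, the function $\til f=f+C_1t+1$ satisfies
\begin{align*}
\til f\geq1,\qquad\square\til f\geq c\tr_gh,\qquad
\tr_hg\leq\tr_{G_0}G\leq e^{C\til f}.
\end{align*}
\end{prop}

\begin{proof}
The arithmetic-geometric mean inequality gives $\frac12\tr_g\hat g+v\geq-C$. The first two claims then follow from (\ref{f:reduction}) and the maximum principle. The equation in (B) implies the usual pointwise inequality for the Hermitian--Yang--Mills flow (cf.\ \cite[Lemma 3.1]{Simpson}),
\begin{align*}
\square\log\tr_{G_0}G\leq|\Lambda_\gw F_{G_0}|_{G_0}\leq C\tr_gh.
\end{align*}
Thus $\log\tr_{G_0}G-C\til f$ is a subsolution for large $C$, and it is initially negative. The inequality $\tr_hg\leq\tr_{G_0}G$ follows from the formula for $G$.
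\end{proof}

\begin{prop}\label{p:beta}
For each $\ep\in(0,\tau)$ there is $C_\ep$ such that
\begin{align*}
|\beta|^2\leq C_\ep+C\ep\til f\qquad\text{on }M\times[0,\tau),
\end{align*}
where $C$ is independent of $\ep$.
\end{prop}

\begin{proof}
We compute $\square|\beta|^2$ from (\ref{f:flow}) and (\ref{f:beta}). The terms involving $S$ cancel, leaving
\begin{align*}
\square|\beta|^2=-|\nabla\beta|^2-\Big(|\overline\nabla\beta|^2+2\re\langle T\circ\overline\nabla\beta,\beta\rangle+Q(\beta,\bar\beta)\Big)-2\re\langle\hat\theta+\alpha',\beta\rangle,
\end{align*}
where $(T\circ\overline\nabla\beta)_i=g^{j\bar k}T_{ij}^p\nabla_{\bar k}\beta_p$. In a unitary frame the bracket equals
\begin{align*}
\sum_{j,p}\Big|\nabla_{\bar j}\beta_p+\sum_i\beta_i\overline{T_{ij\bar p}}\Big|^2.
\end{align*}
Hence $\square|\beta|^2\leq2|\beta||\hat\theta+\alpha'|$.

At a point where $h$ is the identity and $g=\operatorname{diag}(\lambda_1,\lambda_2)$,
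\begin{align*}
|\hat\theta|^2=\frac{|\hat T_{12\bar2}|^2}{\lambda_1\lambda_2^2}+\frac{|\hat T_{21\bar1}|^2}{\lambda_1^2\lambda_2}\leq|\hat T|_h^2\,e^{-v}\tr_gh.
\end{align*}
Since $v\geq W\geq\mathcal J$, hypothesis (\ref{f:hyp}) gives $|\hat\theta+\alpha'|^2\leq C\tr_gh$. Therefore
\begin{align*}
\square|\beta|^2\leq\ep^{-1}|\beta|^2+C\ep\tr_gh.
\end{align*}
Let $t_0=\tau-\ep$. By Proposition \ref{p:f}, the function $e^{-(t-t_0)/\ep}|\beta|^2-C\ep\til f$ is a subsolution on $[t_0,\tau)$ for a large $C$ independent of $\ep$. The exponential factor is at least $e^{-1}$ there, and $\beta$ is bounded on $[0,t_0]$. The claim follows.
\end{proof}

\subsection{A pointwise Lelong--Jensen bound}

The next estimate is a local, pointwise version of the coupled Gaussian bound of \cite{Kahler}, and the proof follows the same idea. On a surface it does not require a K\"ahler reference metric.

\begin{prop}\label{p:LJ}
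Let $g=\hat g+\DD\beta+\ddb f$ be a pluriclosed metric on a compact Hermitian surface $(M,h)$. Suppose that
\begin{align*}
\hat g\leq Ah,\qquad\int_M\gw\wedge\gw_h\leq A,\qquad|\beta|_g^2\leq B,\qquad\tr_hg\leq e^m,
\end{align*}
where $m\geq1$. Then there is $C=C(h,A)$ such that
\begin{align*}
\sup_Mf\leq C\left(1+\|f\|_{L^1(h)}+\sqrt{Bm}\right).
\end{align*}
\end{prop}

\begin{proof}
Given $x\in M$, take holomorphic coordinates $z$ on $\{|z|<3\}$ centered at $x$, in which $h$ is uniformly equivalent to the Euclidean metric. Let $\nu=|z|^{-1}\sum z^j\del_j$. Let $\eta$ be a cutoff function supported in the chart and equal to $1$ on $\{|z|\leq2\}$. As $\gw$ is pluriclosed,
\begin{align*}
\int_M\gw\wedge\ddb\left(\eta\log(|z|^2+\delta)\right)=0.
\end{align*}
The second factor is nonnegative on $\{|z|<2\}$ and is bounded elsewhere, uniformly in $\delta\in(0,1)$. The form $\ddb\log|z|^2$ has kernel spanned by $\nu$, and its other eigenvalue is $|z|^{-2}$. Letting $\delta\to0$, Fatou's lemma gives
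\begin{align}\label{f:LJ}
\int_{|z|<2}|\nu|_g^2\,|z|^{-2}\leq C.
\end{align}

The Euclidean trace of $g$ is positive, so $\sum_jf_{j\bar j}\geq-C-2\re\sum_j\del_{\bar j}\beta_j$. Let $\bar f(r)$ be the mean of $f$ on $\{|z|=r\}$. By the divergence theorem,
\begin{align*}
\bar f'(r)\geq-Cr-Cr^{-3}\int_{|z|=r}|\beta(\nu)|.
\end{align*}
Integrate from $0$ to $r$, average over $r\in[1,2]$, and use $|\beta(\nu)|\leq\sqrt B|\nu|_g$. This yields
\begin{align*}
f(x)\leq C+C\|f\|_{L^1(h)}+C\sqrt B\int_{|z|<2}|\nu|_g\,|z|^{-3}.
\end{align*}
The region $|z|<e^{-m}$ contributes at most $Ce^{m/2}e^{-m}\leq C$ to the last integral. By (\ref{f:LJ}) and Cauchy--Schwarz, the rest contributes at most
\begin{align*}
C\Big(\int_{e^{-m}<|z|<2}|z|^{-4}\Big)^{1/2}\leq C\sqrt m,
\end{align*}
as required.
\end{proof}

\subsection{Mass and \texorpdfstring{$L^1$}{L1} potential estimates}

For $t<\tau$ define
\begin{align*}
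m(t)=\sup_{M\times[0,t]}\til f,\qquad B(t)=1+\sup_{M\times[0,t]}|\beta|^2.
\end{align*}

\begin{prop}\label{p:integral}
For all $t<\tau$,
\begin{align*}
\int_M\gw\wedge\gw_h\leq C,\qquad\int_M\til f\,d\mu\leq C\sqrt{B(t)}.
\end{align*}
\end{prop}

\begin{proof}
Lemma \ref{l:W} and (\ref{f:hyp}) give $\int_0^\tau|\zeta|^2dt\leq C-\mathcal J$ at each point. Hence
\begin{align}\label{f:zeta}
\int_0^\tau\int_M|\zeta|^2\,dV_h\,dt\leq C.
\end{align}
We can write (\ref{f:flow}) as $\del_tg=-\rho+\ddb W-\DD\zeta$. Since $h$ is pluriclosed and $|\zeta|_h^2\leq|\zeta|^2\tr_hg$, integration by parts gives
\begin{align*}
\frac d{dt}\int_M\gw\wedge\gw_h\leq C+C\int_M|\zeta|_h\,dV_h\leq C+C\int_M\gw\wedge\gw_h+\int_M|\zeta|^2dV_h.
\end{align*}
The first claim follows from (\ref{f:zeta}) and Gronwall's inequality.

Next, by (\ref{f:basic}),
\begin{align*}
\int_M\langle\del\phi,\theta\rangle\,d\mu=\tfrac12\int_M\Delta e^{-2\phi}\,dV_g=0,\qquad
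\int_M\dv\beta\,d\mu=-\int_M\langle\beta,\theta-2\del\phi\rangle\,d\mu.
\end{align*}
The first identity shows that $\int_M|\theta-2\del\phi|^2d\mu\leq4\int_M|\zeta|^2d\mu$. Proposition \ref{p:f} gives $v\leq C\til f$, and Lemma \ref{l:W} gives $\del_tW\leq C$ and $d\mu\leq C\,dV_h$. Therefore
\begin{align*}
\frac d{dt}\int_M\til f\,d\mu&=\int_M\left(v+C_1-2\re\dv\beta+\til f\,\del_tW\right)d\mu\\
&\leq C\int_M\til f\,d\mu+C\sqrt{B(t)}\Big(\int_M|\zeta|^2dV_h\Big)^{1/2}.
\end{align*}
As $B$ is nondecreasing, (\ref{f:zeta}) and Gronwall's inequality give the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:criterion}]
Propositions \ref{p:f} and \ref{p:integral} allow us to apply Proposition \ref{p:LJ} to $\til f$ at each time. This gives
\begin{align*}
m(t)\leq C\sup_{[0,t]}\|\til f\|_{L^1(h)}+C\sqrt{B(t)m(t)}.
\end{align*}
For any $k>0$ we have $dV_h\leq e^kd\mu$ on $\{\mathcal J\geq-k\}$. So at times up to $t$,
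\begin{align*}
\|\til f\|_{L^1(h)}\leq m(t)\operatorname{Vol}_h\{\mathcal J<-k\}+Ce^k\sqrt{B(t)}.
\end{align*}
Fix $k$ so large that the first term can be absorbed. We obtain $m(t)\leq C\sqrt{B(t)m(t)}$. By Proposition \ref{p:beta},
\begin{align*}
m(t)\leq CB(t)\leq C_\ep+C\ep\,m(t),
\end{align*}
with $C$ independent of $\ep$. Taking $\ep$ small bounds $m$ on $[0,\tau)$. By Proposition \ref{p:f}, $\tr_{G_0}G$ is then bounded. Since $\det G=\det G_0$, the metrics $G_t$ are uniformly equivalent to $G_0$, and (B) applies.
\end{proof}

\section{Semipositive weights on Kato surfaces}\label{s:Kato}

\subsection{The cyclic cover}

We recall Kato's construction \cite{Kato,Dloussky}. Let $\BB\subset\mathbb C^2$ be a ball or bidisc about $0$, and let $\pi$ be a composition of $b\geq1$ blowups of $\mathbb C^2$ over $0$. Let $\iota$ be a holomorphic embedding of a neighborhood of $\overline\BB$ into $\pi^{-1}(\BB)$, with $\iota(0)\in\pi^{-1}(0)$. Set
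\begin{align*}
F=\pi\circ\iota,\qquad A=\pi^{-1}(\overline\BB)\setminus\iota(\BB).
\end{align*}
Gluing the outer boundary of $A$ to the inner one by $\iota\circ\pi$ gives a compact surface $\Sigma$ with $b_1=1$ and $b_2=b$. The Kato surfaces are the minimal surfaces of this form. As on any minimal non-K\"ahler surface, $K_\Sigma\cdot D\geq0$ for every curve $D\subset\Sigma$ (cf.\ \cite{BHPV}).

The infinite cyclic cover $\til\Sigma$ is a union of copies $A_k$ of $A$, $k\in\mathbb Z$, with the outer boundary of $A_{k+1}$ glued to the inner boundary of $A_k$. Let $X_N$ be the interior of $A_0\cup\dots\cup A_{N-1}$. The maps $F^k\circ\pi$ on $A_k$ fit together to a holomorphic map $\Pi:X_N\to\BB$. With $(z,w)$ the coordinates of $\mathbb C^2$, we set
\begin{align*}
\Xi=\Pi^*(dz\wedge dw).
\end{align*}

Fix a Hermitian metric $h_\Sigma$ on $\Sigma$, and use its lift for all norms in this section. Call a bounded continuous function $\chi$ on $X_N$ a \emph{weight} if every $x\in X_N$ has a neighborhood carrying a holomorphic $2$-form $\vartheta$ such that
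\begin{align}\label{f:weight}
\chi\geq\log|\vartheta|^2\quad\text{near }x,\qquad\chi(x)=\log|\vartheta|^2(x).
\end{align}
In particular $\vartheta(x)\neq0$. A weight defines a semipositive metric on the canonical bundle of $X_N$.

\begin{prop}\label{p:Kato}
On every Kato surface, $X_N$ carries a weight $\chi_N$ for each $N\geq1$.
\end{prop}

\begin{proof}
Restore the removed ball in $A_{N-1}$, and call the resulting surface $\hat X_N$. Then $\Pi$ extends to $\hat X_N\to\BB$ as a composition of $Nb$ blowups over $0$. The form $\Xi$ vanishes exactly on $\mathcal E=\Pi^{-1}(0)$. The only components of $\mathcal E$ on which the canonical bundle has negative degree are the $(-1)$-curves. Each of them meets the restored open ball, since otherwise it would project to a curve $D\subset\Sigma$ with $K_\Sigma\cdot D<0$.

For each $(-1)$-curve choose a transversal disc through a smooth point of $\mathcal E$ in the restored ball, and let $\Gamma$ be the sum of these discs. Let $V$ be the preimage under $\Pi$ of a sufficiently small ball about $0$. Then $\Gamma$ is a divisor in $V$ which misses $\overline{X_N}$, and $K_V+\Gamma$ has nonnegative degree on every component of $\mathcal E$.

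Since $H^1(V,\mathcal O)=0$ and $V$ retracts to $\mathcal E$, a line bundle on $V$ is determined by these degrees. After shrinking $V$, the bundle $K_V+\Gamma$ is therefore represented by each of two disjoint sums of transversal discs. This gives meromorphic $2$-forms $\Theta',\Theta''$ on $V$ which are holomorphic and have no common zero outside $\Gamma$.

Choose a neighborhood $V'\Subset V$ of $\mathcal E$. On $V'\cap X_N$ put
\begin{align*}
\chi_N=\max\left\{\log|\Xi|^2+C_N,\ \log|\Theta'|^2,\ \log|\Theta''|^2\right\},
\end{align*}
and elsewhere put $\chi_N=\log|\Xi|^2+C_N$. For large $C_N$ the first entry realizes the maximum near $\del V'$, and then $\chi_N$ is a weight.
\end{proof}

\subsection{Quadratic growth on Enoki surfaces}

The Enoki surfaces are the Kato surfaces associated with the maps
\begin{align*}
F(z,w)=\left(\kappa z,\ z^bw+P(z)\right),\qquad0<|\kappa|<1,
\end{align*}
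where $P$ is a polynomial of degree at most $b$ with $P(0)=0$ \cite{Enoki,Dloussky,DK}. We spell out the data. Choose $r\in(0,1)$ with
\begin{align}\label{f:r}
r^b+\sup_{|z|\leq r}|P(z)|\leq\tfrac12,
\end{align}
and let $\BB=\{|z|<r,\ |w|<1\}$. Put $y=w-P(z/\kappa)$. Let $\pi$ consist of the $b$ blowups which resolve the meromorphic function
\begin{align*}
\xi=\kappa^by/z^b.
\end{align*}
Then $(z,\xi)$ identifies $\{\xi\neq\infty\}$ with $\mathbb C^2$, and $\iota(z,w)$ is the point with coordinates $(\kappa z,w)$. In particular
\begin{align}\label{f:hole}
\iota(\BB)=\{|z|<|\kappa|r,\ |\xi|<1\}.
\end{align}

\begin{prop}\label{p:Enoki}
On an Enoki surface the weights can be chosen so that $|\chi_N|\leq CN^2$, with $C$ independent of $N$.
\end{prop}

\begin{proof}
The set $\{\xi\neq0\}$ is covered by the charts
\begin{align*}
z=x_1x_2,\qquad y=x_1^ix_2^{i+1},\qquad0\leq i\leq b-1,
\end{align*}
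in each of which $dz\wedge dw/y=dx_1\wedge dx_2$. So $\pi^*(dz\wedge dw/y)$ is holomorphic and nowhere zero on $\{\xi\neq0\}$. These charts, together with $(z,\xi)$, also show that
\begin{align*}
c|z|^b\leq|\pi^*(dz\wedge dw)|\leq C\qquad\text{on }A.
\end{align*}

Let $Z=z\circ\Pi$, which equals $\kappa^kz$ on $A_k$, and let $\delta=|\kappa|^Nr$. On $A_k$ we have
\begin{align*}
\Xi=\kappa^{k+bk(k-1)/2}\,z^{bk}\,\pi^*(dz\wedge dw).
\end{align*}
Since $0\leq k<N$ and $|Z|\leq|z|<1$, it follows that
\begin{align}\label{f:Xi}
|\Xi|\leq C\quad\text{on }X_N,\qquad|\Xi|\geq e^{-CN^2}\quad\text{where }|Z|\geq\delta/2.
\end{align}

Next we construct a nowhere vanishing $2$-form on $U=\{|Z|<\delta\}\subset X_N$. Define polynomials by
\begin{align*}
\gamma_0=0,\qquad\gamma_j(\kappa z)=z^b\gamma_{j-1}(z)+P(z).
\end{align*}
Induction using (\ref{f:r}) gives $|\gamma_j(z)|\leq\frac12$ for $|z|\leq|\kappa|^jr$. Set
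\begin{align*}
\Theta_j=\frac{dz\wedge dw}{w-\gamma_j(z)},\qquad\Theta=\Pi^*\Theta_N.
\end{align*}
We have $F^*(w-\gamma_j)=z^b(w-\gamma_{j-1})$ and $F^*(dz\wedge dw)=\kappa z^b\,dz\wedge dw$. Hence $F^*\Theta_j=\kappa\Theta_{j-1}$. Also $w-\gamma_j(z)=(z/\kappa)^b\big(\xi-\gamma_{j-1}(z/\kappa)\big)$. So on $A_k$, with $j=N-k\geq1$,
\begin{align*}
\Theta=\kappa^k\pi^*\Theta_j=\kappa^k\left(1-\frac{\gamma_{j-1}(z/\kappa)}{\xi}\right)^{-1}\pi^*\frac{dz\wedge dw}{y}.
\end{align*}
On $U\cap A_k$ we have $|z|<|\kappa|^jr$. This gives $|\gamma_{j-1}(z/\kappa)|\leq\frac12$, and by (\ref{f:hole}) it also gives $|\xi|\geq1$. Thus the middle factor has modulus between $\frac23$ and $2$. The norm of the last factor is bounded above and below on the compact set $A\cap\{|\xi|\geq1\}$. We conclude that $\Theta$ is holomorphic on $U$, with
\begin{align}\label{f:Theta}
e^{-CN}\leq|\Theta|\leq C.
\end{align}

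By (\ref{f:Xi}) and (\ref{f:Theta}) there is $C_2$, independent of $N$, such that $\log|\Xi|^2+C_2N^2>\log|\Theta|^2$ where $\delta/2\leq|Z|<\delta$. Therefore
\begin{align*}
\chi_N=\begin{cases}
\max\left\{\log|\Xi|^2+C_2N^2,\ \log|\Theta|^2\right\}&\text{if }|Z|<\delta,\\
\log|\Xi|^2+C_2N^2&\text{if }|Z|>\delta/2
\end{cases}
\end{align*}
is well defined and continuous, and it satisfies (\ref{f:weight}). The same two estimates give $|\chi_N|\leq CN^2$.
\end{proof}

\section{Proofs of Theorems \ref{t:main} and \ref{t:Kato}}

Throughout this section $\Sigma$ is a Kato surface and $p:M\to\Sigma$ is a composition of blowups, possibly trivial, with exceptional set $E$. Let $\til M\to\til\Sigma$ be the induced map of cyclic covers. We regard the weights $\chi_N$ as functions on the preimage of $X_N$ in $\til M$.

\subsection{Choice of background}

We use Buchdahl's criterion \cite{Buchdahl}. Let $\varphi$ be a real $\del\delb$-closed $(1,1)$-form on a compact surface, and let $\psi$ be a pluriclosed metric. Suppose that $\int\varphi^2>0$, that $\int\varphi\wedge\psi>0$, and that $\int_D\varphi>0$ for all irreducible curves $D$ with $D^2<0$. Then $\varphi+\ddb\eta>0$ for some smooth function $\eta$.

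\begin{lemma}\label{l:background}
Every class in $\mathcal P$ contains a pluriclosed metric which is K\"ahler near $E$. If $M=\Sigma$, then $\tau^*=\infty$ for every $\gw_0$.
\end{lemma}

\begin{proof}
Choose $u_0\in C^\infty(\til M)$ which increases by $1$ under the deck transformation taking $A_k$ to $A_{k+1}$. Then $\varrho=\ddb u_0$ is a $d$-exact form on $M$. Let $\psi$ be a pluriclosed metric. We claim that $\int\varrho\wedge\psi\neq0$. If not, we could add a function on $M$ to $u_0$ to make $\varrho$ anti-self-dual with respect to $\psi$, and hence zero. Then $\del u_0$ would be a nonzero holomorphic $1$-form on $M$, which is impossible when $b_1=1$. Replacing $\varrho$ by $-\varrho$ if needed, assume $\int\varrho\wedge\psi>0$.

Let $V_0$ be the preimage of a union of small disjoint balls about the points of $p(E)$. Since $H^1(V_0,K)=0$ and $H^2(V_0,\mathcal O)=0$, we can solve $\del\psi=\delb\del\alpha$ on $V_0$ for a $(1,0)$-form $\alpha$. Cut $\alpha$ off away from $E$, and put
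\begin{align*}
\varphi=\psi+\delb\alpha+\del\bar\alpha+\lambda\varrho.
\end{align*}
This form is closed near $E$ and lies in $[\psi]$, so it has positive integral on every curve. Both $\int\varphi^2$ and $\int\varphi\wedge\psi$ are affine in $\lambda$ with positive slope. For large $\lambda$, Buchdahl's criterion gives the first claim.

The second claim goes back to \cite{PCFReg}. It follows by taking $\psi=\gw_0$ and applying the criterion to $\gw_0-t\rho+\lambda\varrho$, using $K_\Sigma\cdot D\geq0$.
\end{proof}

\subsection{Harnack estimate on the cover}

Let $g_t$ be a pluriclosed flow on $M\times[0,\tau)$, $\tau<\infty$, with the notation of \S\ref{s:criterion}. Take $u_0$ as in the last proof, and arrange that it is locally constant over an open neighborhood $V$ of $E$. The function $\Delta u_0$ descends to $M$. Solve
\begin{align*}
\square q=\Delta u_0,\qquad q_0=0
\end{align*}
on $M$, and put $u=u_0+q$. Then $\square u=0$ on $\til M$.

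The following estimate is related to the time derivative bounds for heat solutions along Ricci flow due to Bamler and Zhang \cite{BZ}. Here it results from the freedom to add $u$ to the dilaton.

\begin{prop}\label{p:Harnack}
We have $|\del u|^2\leq C$. Moreover, for $x\in M$ and $0\leq t'<t<\tau$,
\begin{align}\label{f:Harnack}
|q(x,t)-q(x,t')|^2\leq C(t-t')\big(C-W(x,t)\big).
\end{align}
\end{prop}

\begin{proof}
For every $\lambda\in\mathbb R$ we have $\square(\phi+\lambda u)=|\theta|^2$. The function $\mathcal R^{\phi+\lambda u}$ involves only derivatives of $u$, so it descends to $M$. By (A) and the maximum principle,
\begin{align*}
\mathcal R^{\phi+\lambda u}\geq-C(1+\lambda^2),
\end{align*}
with $C$ independent of $\lambda$. Dividing by $\lambda^2$ and letting $\lambda\to\infty$ gives the gradient bound. By (\ref{f:Wdot}),
\begin{align*}
\del_t(W-2\lambda u)=-s_C-2\Delta(\phi+\lambda u)\leq-\mathcal R^{\phi+\lambda u}\leq C(1+\lambda^2).
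\end{align*}
Integrating in time at the point $x$ and using $W(x,t')\leq C$, we find
\begin{align*}
2\lambda\big(q(x,t')-q(x,t)\big)\leq C-W(x,t)+C(t-t')\lambda^2.
\end{align*}
This holds for all $\lambda$, and optimizing gives (\ref{f:Harnack}).
\end{proof}

\subsection{Localized volume estimate}

Let $J=\log(p^*\gw_{h_\Sigma}^2/\gw_h^2)$. This function is smooth off $E$, tends to $-\infty$ along $E$, and is integrable. For a local $2$-form $\vartheta$ on $\til\Sigma$,
\begin{align}\label{f:J}
\log|p^*\vartheta|_h^2=J+p^*\log|\vartheta|_{h_\Sigma}^2.
\end{align}
Define the nondecreasing functions
\begin{align*}
L(t)=1+\sup_{M\times[0,t]}(J-W)_+,\qquad Y(t)=\sup_{M\times[0,t]}|q|.
\end{align*}

\begin{prop}\label{p:volume}
There is $C$ such that, for all $t_1<\tau$ and all integers $N\geq C(1+Y(t_1))$,
\begin{align*}
L(t_1)\leq C+4\sup_{X_N}|\chi_N|.
\end{align*}
\end{prop}

\begin{proof}
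Write $\Lambda=\sup|\chi_N|$. Let $C_3=1+2\sup|\del u|^2$, and fix $t_*\in[0,\tau)$ with $C_3(\tau-t_*)\leq\frac12$. We may assume $t_1>t_*$. Take $t_2\in(t_*,t_1]$ and a point $x\in\til M$ not lying over $E$. Let $u_*=u(x,t_2)$, and consider the compact set
\begin{align*}
\Omega=\left\{(x',t)\in\til M\times[t_*,t_2]\ \big|\ |u(x',t)-u_*|\leq1\right\}.
\end{align*}
On $\Omega$ we have $|u_0-u_*|\leq1+Y(t_1)$, while $|u_0-k|\leq C$ over $A_k$. After moving $x$ by a deck transformation, the hypothesis on $N$ therefore ensures that $\Omega$ lies over $X_N$.

On $\Omega$ define
\begin{align*}
\Psi=W-J-\chi_N+L(t_1)\left((u-u_*)^2+C_3(t-t_*)\right).
\end{align*}
This tends to $+\infty$ over $E$, so it attains its minimum away from $E$. Suppose that at the minimum point $t>t_*$ and $|u-u_*|<1$. Choose $\vartheta$ as in (\ref{f:weight}) at that point, and replace $\chi_N$ by $p^*\log|\vartheta|^2_{h_\Sigma}$ in the definition of $\Psi$. We get a smooth local function $\Psi'\geq\Psi$ with equality at the point, so $\square\Psi'\leq0$ there. On the other hand, Lemma \ref{l:W} and (\ref{f:J}) give
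\begin{align*}
\square\Psi'=L(t_1)\left(C_3-2|\del u|^2\right)>0,
\end{align*}
a contradiction.

The minimum is thus attained where $t=t_*$ or $|u-u_*|=1$. In the first case $\Psi\geq-L(t_*)-\Lambda$, and in the second $\Psi\geq-\Lambda$. Evaluating $\Psi$ at $(x,t_2)$ gives
\begin{align*}
(J-W)(x,t_2)\leq L(t_*)+2\Lambda+\tfrac12L(t_1).
\end{align*}
Taking the supremum over $x$ and $t_2$, we conclude that $L(t_1)\leq2+2L(t_*)+4\Lambda$.
\end{proof}

\subsection{Main proofs}

If $\tau<\tau^*$, Lemma \ref{l:background} provides metrics $\hat\gw_0\in[\gw_0]$ and $\hat\gw_\tau\in[\gw_0]-\tau c_1(M)$ whose torsion vanishes near $E$. If in addition $L$ is bounded on $[0,\tau)$, then (\ref{f:hyp}) holds with $\mathcal J=J-\sup L$, and the flow extends past $\tau$ by Theorem \ref{t:criterion}. For both theorems it therefore suffices to bound $L$.

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose the maximal existence time $\tau$ is smaller than $\tau^*$. By Propositions \ref{p:Enoki} and \ref{p:volume},
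\begin{align}\label{f:final}
L(t)\leq C\left(1+Y(t)^2\right).
\end{align}
Fix $\ep\in(0,\tau)$. On $M\setminus V$ the function $J$ is bounded, so $C-W\leq CL(t)$ there up to time $t$. Applying (\ref{f:Harnack}) with $t'=\tau-\ep$ gives
\begin{align*}
|q|\leq Y(\tau-\ep)+C\sqrt{\ep L(t)}\qquad\text{on }(M\setminus V)\times[0,t].
\end{align*}
On $V$ we have $\square q=0$ and $q_0=0$, so the maximum principle extends this bound to $M\times[0,t]$. Substituting in (\ref{f:final}),
\begin{align*}
L(t)\leq C\left(1+Y(\tau-\ep)^2\right)+C\ep L(t),
\end{align*}
with $C$ independent of $\ep$ and $t$. Choosing $\ep$ with $C\ep\leq\frac12$ bounds $L$ on $[0,\tau)$. The flow then extends past $\tau$, a contradiction. The last statement of the theorem follows from Lemma \ref{l:background}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Kato}]
We may assume $1<a<2$. The maximum principle for $\phi$ and the inequality $\del_tv\geq-s_C$ give
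\begin{align*}
-W(x,t)=2\phi-v\leq\int_0^t\Big(\sup_M|T|^2+\sup_M|s_C|\Big)dt\leq C(\tau-t)^{1-a}.
\end{align*}
Let $t_j=(1-2^{-j})\tau$. For $t\in[t_j,t_{j+1}]$, estimate (\ref{f:Harnack}) yields
\begin{align*}
|q(x,t)-q(x,t_j)|\leq C\,2^{-j(2-a)/2}.
\end{align*}
These bounds are summable, so $Y$ is bounded on $[0,\tau)$. We may therefore use a single value of $N$ in Proposition \ref{p:volume}, with the weight from Proposition \ref{p:Kato}. Hence $L$ is bounded and the flow extends.
\end{proof}

\end{document}
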